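\documentclass[11pt]{article}
\usepackage{times,amsthm,amsmath,amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\Q{\mathcal Q}
\def\D{\mathcal D}
\def\W{\mathcal W}
\def\NN{\mathcal N}
\def\1{\mathbf 1}
\def\<{\langle}
\def\>{\rangle}
\def\ve{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}
\def\sp{\operatorname{sp}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Absence of absolutely continuous spectrum\\ for Gaussian random Hamiltonians in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
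We prove that a Schr\"odinger operator on $\R^2$ with a stationary Gaussian potential almost surely has no absolutely continuous spectrum, at any energy and for any non-zero coupling. The covariance is assumed to be H\"older continuous and compactly supported, with Fourier transform bounded below by a negative power. An arbitrary bounded background potential may be added. The proof also bounds the Kubo conductivity uniformly in the relaxation time.
\end{abstract}

\section{Introduction}

In \cite{Ma}, M.~M\u antoiu studied families of Hamiltonians indexed by the points of a dynamical system and described their spectra and essential spectra in terms of quasi-orbits. In the presence of an ergodic measure, he recovered two classical facts (cf.\ \cite{PF}): the spectrum is almost surely constant, and it has no discrete part. He singled out unbounded symbols as the case that spectral theorists would want next. For such random families the central question is finer than the location of the essential spectrum. One wants to know whether it contains extended states, that is, an absolutely continuous part. We answer this question for a basic class of models in the plane.

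Let us consider in $L^2(\R^2)$ the quantization of the symbol $|\xi|^2+V_{\rm b}(x)+V_\omega(x)$,
\begin{equation}\label{ham}
H_\omega=-\Delta+V_{\rm b}+V_\omega .
\end{equation}
Here $V_{\rm b}$ is any bounded real function and $V_\omega$ is a real centered stationary Gaussian field. We ask that the covariance be H\"older continuous and compactly supported, and that its Fourier transform be bounded below by some negative power. The variance may be arbitrarily small. Our main result, Theorem \ref{main}, is that
\begin{equation}\label{res}
\sp_{\rm ac}(H_\omega)=\varnothing\qquad\text{almost surely}.
\end{equation}

The scaling theory of \cite{AALR} predicts that there are no extended states in two dimensions. In dimension one this is classical \cite{GMP,Ko}. For Gaussian potentials in higher dimensions, localization is known at low energies \cite{FLM,Ue}. For the Anderson model on $\Z^2$ the question is the second problem in \cite{Si}, and a recent preprint of OpenAI \cite{OA} presents a proof of pure point spectrum for uniformly distributed site potentials. As far as we know, \eqref{res} is the first result covering all energies for an ergodic Gaussian potential on $\R^2$.

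We use no theorem from \cite{OA}, but we owe our starting point to it. One adds absorption to the Hamiltonian and forms a Dirichlet energy from the squared scattering amplitudes. If an absorber \emph{of rank one} is replaced by a real perturbation with a Cauchy distributed coefficient, the mean of this energy does not increase. The vanishing capacity of the plane then comes into play. On the lattice, changing one site potential is a perturbation of rank one. In the continuum no non-zero potential has finite rank, and the argument giving the favorable sign no longer applies.

To overcome this, we show that absorption at a point can be imitated by smooth real potentials, accurately enough and at a small enough Gaussian cost. If the absorption is $\eta$, the relative error is $|\log\eta|^{-2}$ and the cost is $\eta^{-o(1)}$. These bounds allow us to remove the absorption altogether, while the law of the potential is deformed along an explicit flow.

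Section \ref{energy} contains the algebra of the scattering energy. In Section \ref{imit} we construct smooth potentials which act as point interactions up to an arbitrarily high order, in a background that is merely bounded. They are used in Section \ref{replace} to prove the basic deterministic inequality. Sections \ref{gauss} and \ref{cell} turn it into an inequality for Gaussian averages. The flow is constructed in Section \ref{flow}, and the spectral consequences are drawn in Section \ref{spec}. We end with some examples.

We do not prove that the spectrum is pure point. The reality of the Hamiltonian is used in an essential way, so magnetic fields are not covered.

\section{Absorption and point scatterers}

\subsection{The scattering energy}\label{energy}

For $j\in\Z^2$ we set $\Box_j=j+[-\frac12,\frac12)^2$ and $\Box_j^n=\bigcup_{|k-j|\le n}\Box_k$, with the maximum norm on $\Z^2$. Functions on $\Z^2$ are also regarded as step functions on $\R^2$. For an operator $A$ we write $A^\top$ for its transpose, $\Im A=(A-A^*)/2i$, and $\|A\|_2$ for its Hilbert--Schmidt norm. The operator $u\otimes u$ has kernel $u(x)u(y)$.

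Throughout Section 2, $V$ is bounded and real, and $H=-\Delta+V$ acts on a large square $\Lambda$ with Dirichlet conditions. We fix $E\in\R$ and an \emph{absorption} $\Gamma:\Z^2\to(0,1]$. A \emph{perturbation} is a bounded operator $A=A^\top$ with $\Im A\le0$. It is \emph{real} if $\Im A=0$. The operators
$$
G_A=(H-E-i\Gamma+A)^{-1},\qquad G=G_0
$$
are Hilbert--Schmidt, equal to their transposes, and satisfy
\begin{equation}\label{ward}
\Im G_A=G_A^*(\Gamma-\Im A)G_A=G_A(\Gamma-\Im A)G_A^* .
\end{equation}
Consequently
\begin{equation}\label{contr}
\|B_1^{1/2}G_AB_2^{1/2}\|\le1\qquad\text{if }\ 0\le B_1,B_2\le\Gamma-\Im A .
\end{equation}
We also need spectral averaging (cf.\ \cite{CH}): for a real perturbation $B\ge0$,
\begin{equation}\label{aver}
\int_\R\Im\<B^{1/2}u,G_{A+tB}B^{1/2}u\>\,dt\le\pi\|u\|^2 .
\end{equation}
Indeed, the integrand extends to a non-negative harmonic function on $\Im t<0$, bounded by $\|u\|^2/|\Im t|$.

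Let $K=\Gamma^{1/2}G\Gamma^{1/2}$. By \eqref{ward}, $K^*K=KK^*=\Im K$, so $S=1+2iK$ is unitary. The \emph{scattering energy} of a bounded real function $F$ is
\begin{equation}\label{defQ}
\Q(F)=\iint|K(x,y)|^2\big(F(x)-F(y)\big)^2dx\,dy=2\tr(F^2\Im K)-2\tr(FKFK^*).
\end{equation}
When $F$ is fixed and the potential varies we write $\Q[V]$. We set
$$
\Psi_A=G_A\Gamma^{1/2}F,\qquad\Psi=\Psi_0,\qquad Y_A=\Gamma^{1/2}(G-G_A)\Gamma^{1/2},
$$
$$
\ell(A)=2i\tr(S^*FY_AF)=2i\tr(S^*\Psi^\top A\Psi_A),\qquad q(Y)=\tr(FYFY^*).
$$
The rows $\Psi(x)$ of the kernel of $\Psi$ form an $L^2$-valued function. It solves $(H-E-i\Gamma)\Psi=0$ wherever $F=0$, and interior elliptic estimates apply to it coordinatewise.

\begin{Lemma}\label{alg}
\begin{enumerate}
\item[(i)] For a bounded real potential $A$ one has $\Q[V+A]-\Q[V]=\Re\ell(A)-2q(Y_A)$.
\item[(ii)] If $F=0$ on $\Box_j$, the derivative of $\Q(F)$ with respect to $\Gamma_j$ is
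$$
\partial_j\Q(F)=\int_{\Box_j}\mathsf n(p)\,dp,\qquad \mathsf n(p)=2\Re\tr\big(S^*\Psi(p)^\top\Psi(p)\big).
$$
\item[(iii)] If $A-A'$ has rank at most one, then
$q(Y_A)\ge-2\|Y_AF\|_2\|Y_{A'}F\|_2-\|Y_{A'}F\|_2^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Replace $K$ by $K-Y_A$ in \eqref{defQ} and use $2iS^*=2i+4K^*$.

(ii) The last expression in \eqref{defQ} involves $K(x,y)$ only where $F(x)F(y)\ne0$. So the same computation applies to $A=-it\1_{\Box_j}$, and we differentiate at $t=0$.

(iii) The operator $Y_A-Y_{A'}$ has rank at most one and equals its transpose, so it is $v\otimes v$ for some $v$. Hence $q(Y_A-Y_{A'})=\<v,Fv\>^2\ge0$. Expand this and use $|\tr(FY_AFY_{A'}^*)|\le\|FY_A\|_2\|Y_{A'}F\|_2$ and $\|FY_A\|_2=\|Y_AF\|_2$.
\end{proof}

The square appearing in the proof of (iii) is the one behind the single-port comparison in \cite{OA}.

\subsection{Smooth potentials imitating a point scatterer}\label{imit}

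We fix an integer $m\ge2$ and give $H^m(\R^2)$ the scalar product $\<u,v\>_m=\int v\,(1-\Delta)^m\bar u$. For small $\eta>0$ we set
$$
L=\log(1/\eta),\qquad r=L^{-1/(10m+10)} .
$$
Given $p\in\R^2$, let $D_k$ be the disc of center $p$ and radius $kr$. We call $V$ \emph{tame at $p$} if $|V-E|\le1/r$ on $D_6$. An operator $A$ is \emph{supported in} $D_2$ if $A=\1_{D_2}A\1_{D_2}$. For such an $A$, let $R_A$ be the inverse of $-\Delta+V-E+A$ on $D_6$ with Dirichlet conditions, when it exists.

\begin{Definition}
Two real perturbations $A_1,A_2$ supported in $D_2$ are \emph{$\ve$-equivalent} if
$$
\|R_{A_1}\|,\|R_{A_2}\|\le\eta^{-1/4}\qquad\text{and}\qquad\|\1_{D_6\setminus D_2}(R_{A_1}-R_{A_2})\1_{D_6\setminus D_2}\|\le\ve .
$$
\end{Definition}

All cut-off functions attached to the discs $D_k$ are rescaled copies of fixed ones. Let $V$ be tame and let $g=R_0(\cdot,p)$. Take $\zeta_0\in C_c^\infty(D_2)$ equal to $1$ on $D_1$ and set
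$$
b=(-\Delta+V-E)\big((1-\zeta_0)g\big).
$$
This function is real, it is supported in $D_2\setminus D_1$, and $\|b\|\le C/r$. Since $b$ differs from the Dirac mass at $p$ by $(-\Delta+V-E)(\zeta_0g)$, we have
\begin{equation}\label{mean}
\textstyle\int b\,\psi=\psi(p)\qquad\text{whenever }(-\Delta+V-E)\psi=0\text{ in }D_3 .
\end{equation}
Seen from outside $D_2$, the perturbations $\lambda\,b\otimes b$ are thus the point interactions at $p$ (cf.\ \cite{AGHH}).

\begin{Proposition}\label{synth}
Let $\ve$ be a fixed negative power of $L$. For small $\eta$ there is a set $\W_p$ of at most $L^C$ real functions in $C_c^\infty(D_1)$ with the following properties. It is a translate of $\W_0$, it spans a space of dimension at most $C$, and its elements satisfy $\|W\|_m\le CL^{1/5}$.

Let $V$ be tame at $p$. Then for all $1/\lambda\in[-1/\ve,1/\ve]$ outside a set of Lebesgue measure at most $\ve$, there exist $W_\lambda\in\W_p$ and $\mu_\lambda\in\R$, measurable in $(V,\lambda)$, such that
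$$
W_\lambda\ \text{ is $\ve$-equivalent to }\ \lambda\,b\otimes b,\qquad W_\lambda+\mu_\lambda\,b\otimes b\ \text{ is $\ve$-equivalent to }\ 0 .
$$
\end{Proposition}

The point is that the exponent $1/5$ does not depend on the accuracy. We achieve this by cancelling finitely many scattering coefficients, an idea also used in near-cloaking \cite{AKLL}.

Write $x_1+ix_2=\rho e^{i\theta}$ and set $h_0=1$, $h_a=\rho^a\cos a\theta$, $h_{-a}=\rho^a\sin a\theta$ for $a\ge1$. Let $R_\infty$ be the operator on the unit disc with kernel $-\frac1{2\pi}\log|x-y|$. For small real $W$, smooth and compactly supported in this disc, consider the real symmetric matrix
$$
\mathcal T(W)=\big(\<h_a,W(1+R_\infty W)^{-1}h_{a'}\>\big)_{|a|,|a'|\le n}.
$$

\begin{Lemma}\label{invis}
For every $n$ there is a $W_*$ such that $\mathcal T(W_*)=0$ and the differential of $\mathcal T$ at $W_*$ maps onto the real symmetric matrices.
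\end{Lemma}

\begin{proof}
For radial $W$ the matrix is diagonal, with equal entries at $a$ and $-a$. The differentials at $0$ of these $n+1$ entries are non-zero multiples of $\int W\rho^{2a}$. They are independent on radial functions supported in $\frac12<\rho<1$. Fix a smooth radial $W^0\ge0$, supported in $\rho<\frac12$ and equal to $\rho^{-2}$ for $\frac18\le\rho\le\frac14$. By the implicit function theorem, for some small $e>0$ there is a small radial $W_*$ with $\mathcal T(W_*)=0$ and $W_*=eW^0$ for $\rho\le\frac12$.

The differential at $W_*$ is $W\mapsto(\int Wu_au_{a'})$, where $u_a=(1+R_\infty W_*)^{-1}h_a$. So it suffices to show that the products $u_au_{a'}$, $a\le a'$, are linearly independent. We may pass to the complex basis $u_a=y_a(\rho)e^{ia\theta}$. On $[\frac18,\frac14]$ one has
$$
y_a=c_a\rho^{k_a}+c_a'\rho^{-k_a},\qquad k_a=\sqrt{a^2+e}.
$$
As $y_a$ is a non-zero regular solution and $W^0\ge0$, we have $y_ay_a'\ge0$ there, which forces $c_a\ne0$. Products with different $a+a'$ have different angular dependence. For fixed $a+a'$, the largest exponents $k_a+k_{a'}$ are distinct, because $a\mapsto k_a$ is strictly convex.
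\end{proof}

\begin{proof}[Proof of Proposition \ref{synth}]
We rescale so that $p=0$ and $D_k$ has radius $k$. The operator becomes $-\Delta+U$ with $|U|\le r$. The integer $n$ will be chosen at the end.

(i) We recall the local expansion of solutions (cf.\ \cite{HW}). If $|f|\le|x|^k$ on the unit disc, then $\Delta v=f$ has a solution, linear in $f$, with $|v|\le C_k|x|^{k+1}$. To get it, subtract from $\log|x-y|$ its Taylor polynomial of degree $k$ in $x$. A contraction argument then gives real solutions $\varphi_a=h_a+O(|x|^{|a|+1})$ in $D_1$, for $|a|\le n$. Likewise, a solution which is $O(|x|^k)$ equals a homogeneous harmonic polynomial of degree $k$ up to $O(|x|^{k+1})$. By induction, every solution $\psi$ in $D_1$ with $\|\psi\|\le1$ satisfies
\begin{equation}\label{jet}
\psi=\sum_{|a|\le n}c_a\varphi_a+O(|x|^{n+1})\quad\text{for }|x|\le\tfrac12,\qquad c_a=O(1),\quad c_0=\psi(0).
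\end{equation}

(ii) Let $r'$ be a fixed multiple of $r$. Set $a_0=\frac1{2\pi}\log(6/r')$ and $R_*=R_0-a_0\,\varphi_0\otimes\varphi_0$. Uniformly for $|x|,|y|\le1$,
$$
R_*(r'x,r'y)=R_\infty(x,y)+O(r|\log r|),\qquad r'^{-|a|}\varphi_a(r'x)=h_a(x)+O(r).
$$
For $W=r'^{-2}\widetilde W(\cdot/r')$ let $\mathfrak t_*$ be the bilinear form of $W(1+R_*W)^{-1}$. Its matrix in the basis $r'^{-|a|}\varphi_a$, as a function of $\widetilde W$ near $W_*$, is $C^1$-close to $\mathcal T$. Restrict $\widetilde W$ to a finite-dimensional affine space through $W_*$ on which the differential of $\mathcal T$ is invertible. The inverse function theorem gives $\gamma_0>0$, depending only on $n$, such that for each $|\gamma|\le\gamma_0$ some $\widetilde W$ near $W_*$ satisfies
$$
\mathfrak t_*(\varphi_a,\varphi_{a'})=\gamma\,\varphi_a(0)\varphi_{a'}(0),\qquad|a|,|a'|\le n .
$$

(iii) We use the two values $r'=r$ and $r'=re^{-4\pi/\gamma_0}$. The corresponding numbers $a_0$ differ by $2/\gamma_0$. So every real $\alpha$ is of the form $a_0+1/\gamma$ with $|\gamma|\le\gamma_0$, for one of the two values. Assume $\ve/4\le|\alpha|\le2/\ve$. The form of $W(1+R_0W)^{-1}$ is
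$$
\mathfrak t(\varphi,\psi)=\mathfrak t_*(\varphi,\psi)-\frac{a_0}{\gamma\alpha}\,\mathfrak t_*(\varphi,\varphi_0)\,\mathfrak t_*(\varphi_0,\psi).
$$
By \eqref{jet}, it equals $\varphi(0)\psi(0)/\alpha+O(r^n\ve^{-2})$ on normalized solutions in $D_1$. Now $R_W=R_0-R_0W(1+R_0W)^{-1}R_0$, and $R_0$ maps functions supported outside $D_1$ to solutions in $D_1$. Therefore $\|R_W\|\le L^C$ and
\begin{equation}\label{point}
R_W=R_0-\alpha^{-1}g\otimes g+O(r^n\ve^{-2})\qquad\text{on }L^2(D_6\setminus D_1).
\end{equation}
These bounds persist if $\widetilde W$ is rounded to a grid whose mesh is a sufficiently large negative power of $L$. The grid defines $\W_p$. In the original variables, $\|W\|_m\le Cr^{-2(m+1)}=CL^{1/5}$.

(iv) One has $R_0b=g$ outside $D_2$. The numbers $a_1=\<b,R_0b\>$ and $a_2=\<b,g\>$ are bounded. By the rank one resolvent formula, $R_{\lambda b\otimes b}=R_0-\alpha^{-1}g\otimes g$ outside $D_2$, with $\alpha=1/\lambda+a_1$. We let $W_\lambda$ be the potential attached to this $\alpha$, and define $\mu_\lambda$ by $1/\mu_\lambda=2a_2-a_1-\alpha$. We exclude the values of $\alpha$ within $\ve/4$ of $0$ or $a_2$, and the two values for which $\lambda$ or $\mu_\lambda$ is infinite. Up to errors $O(r^n\ve^{-2})$,
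$$
R_{W_\lambda}b=\Big(1-\frac{a_2}\alpha\Big)g\ \text{ outside }D_2,\qquad\frac1{\mu_\lambda}+\<b,R_{W_\lambda}b\>=-\frac{(\alpha-a_2)^2}\alpha .
$$
By the same formula, adding $\mu_\lambda b\otimes b$ cancels the term $\alpha^{-1}g\otimes g$ in \eqref{point} outside $D_2$. The error is $O(r^n\ve^{-C'})$ with $C'$ absolute, and the norm of the resolvent stays below a power of $L$. It remains to take $n$ large.
\end{proof}

\subsection{Replacing absorption by real potentials}\label{replace}

We fix $j$, a square $\Omega$ with $\Box_j^1\subset\Omega\subset\Lambda$, and a point $p\in\Box_j$. We assume that
\begin{equation}\label{stand}
F=0\ \text{ on }\Omega,\qquad\Gamma\ge\eta\ \text{ everywhere},\qquad\Gamma\le C\eta\ \text{ on }\Omega .
\end{equation}
Errors will be measured by $M=\|\1_\Omega\Psi\|_2^2$. The letter $P$ stands for any quantity of the form
$$
C\big(L+\sup\nolimits_{\Box_j^1}|V-E|\big)^{C_0}
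$$
with an \emph{absolute} exponent $C_0$. For instance, $|\Psi|^2+|\nabla\Psi|^2\le PM$ on $D_6$. For a fixed $a\ge3$ we put
$$
\sigma=L^{-a},\qquad\kappa=\sigma^4,\qquad\delta=\sigma^7,\qquad\tau=\delta^{m+3},\qquad\ve=\tau^7 .
$$
Let $w\ge0$ be a smooth mollifier of integral $1$, centered at $p$, of radius $\delta$. Let $\chi\in C_c^\infty(D_5\setminus\overline{D_2})$ take values in $[0,1]$ and equal $1$ on $D_4\setminus D_3$. Set
$$
B=w+\kappa\chi,\qquad\mathcal A_p=\frac2{\pi\tau}\int_{\sin\theta\ge\sigma}\Re\ell(\tau e^{-i\theta}B)\,\sin\theta\,d\theta,
$$
where $0<\theta<\pi$, and
$$
\mathcal J_p\Q=\frac1\pi\,{\rm p.v.}\!\int_{-\tau}^\tau\big(\Q[V+\lambda B]-\Q[V]\big)\Big(\frac1{\lambda^2}-\frac1{\tau^2}\Big)d\lambda .
$$

\begin{Proposition}\label{det}
Let $\eta$ be small.
\begin{enumerate}
\item[(i)] For every $V$ one has $\ \mathsf n(p)\ge\mathcal J_p\Q+\mathcal A_p-\sigma PM$.
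\item[(ii)] If $V$ is tame at $p$, then
$$
\mathcal A_p\ge\sum_{W\in\W_p}\int_{-1}^1\big(\Q[V+W+t\chi]-\Q[V]\big)\,\mathsf k(W,t)\,dt-\sigma PM .
$$
The rates satisfy $0\le\mathsf k\le C\tau^{-3}$. They depend measurably on $p$ and $V|_{D_6}$, and do not depend on $F$, $\Gamma$ or the rest of $V$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) The function $u(\lambda)=\Re\ell(\lambda B)$ is harmonic near the closed lower half-disc of radius $\tau$, and $u(0)=0$. Differentiating the Poisson formula at the origin gives
$$
\frac d{dy}u(-iy)\Big|_{y=0}=\frac1\pi\,{\rm p.v.}\!\int_{-\tau}^\tau u(\lambda)\Big(\frac1{\lambda^2}-\frac1{\tau^2}\Big)d\lambda+\frac2{\pi\tau}\int_0^\pi u(\tau e^{-i\theta})\sin\theta\,d\theta .
$$
The left side is $2\Re\tr(S^*\Psi^\top B\Psi)=\mathsf n(p)+O\big((\delta+\kappa)PM\big)$. For $\lambda=\tau e^{-i\theta}$, the resolvent identity and \eqref{contr} give
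\begin{equation}\label{arc}
\|B^{1/2}\Psi_{\lambda B}\|_2\le\frac2{\sin\theta}\|B^{1/2}\Psi\|_2,\qquad|\ell(\lambda B)|\le2\tau\|B^{1/2}\Psi\|_2\|B^{1/2}\Psi_{\lambda B}\|_2 .
\end{equation}
So the part $\sin\theta<\sigma$ of the arc contributes at most $\sigma PM$.

On the segment we use Lemma \ref{alg} (i). The operator $B_0=B-w\otimes w$ is non-negative, since $\<\psi,(w-w\otimes w)\psi\>$ is the variance of $\psi$ under $w\,dx$. For the same reason $\|B_0^{1/2}\Psi\|_2^2\le(\delta^2+\kappa)PM$. We have $Y_{\lambda B}F=\lambda\Gamma^{1/2}G_{\lambda B}B\Psi$, so \eqref{ward} and \eqref{aver} yield
$$
\int_\R\|Y_{\lambda B}F\|_2^2\,\frac{d\lambda}{\lambda^2}\le\pi\|B^{1/2}\Psi\|_2^2,
$$
and the same holds for $B_0$. By Lemma \ref{alg} (iii), the terms $q(Y_{\lambda B})$ contribute at least $-\kappa^{1/2}PM$.

\medskip
(ii) Fix $\lambda_0=\tau e^{-i\theta}$ with $\sin\theta\ge\sigma$. Set
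$$
t_0=\kappa\lambda_0,\qquad y=|\Im t_0|\in[\tau^2,\kappa\tau],\qquad B'=b\otimes b+\kappa\chi .
$$
Choose $\zeta\in C_c^\infty(D_4)$ equal to $1$ near $\overline{D_3}$. We proceed in four steps.

\smallskip
\emph{Step 1: from $B$ to $B'$.} Let $u$ be $\Psi_{\lambda_0B}$ or $\Psi_{\lambda_0B'}$. In $D_4$ it solves $(H-E)u=Xu$, where $X$ has norm at most $C\delta$ on $L^2(D_4)$. Write
$$
\zeta u=R_0\zeta Xu+R_0[-\Delta,\zeta]u .
$$
The operator $R_0[-\Delta,\zeta]$ is bounded and only involves the region where $\chi=1$. Using the first bound in \eqref{arc}, valid also for $B'$, we get
$$
\|\1_{D_4}u\|_2^2\le C\|\chi^{1/2}u\|_2^2\le\kappa^{-1}\sigma^{-2}PM .
$$
The first term of the decomposition is pointwise at most $C\delta\|\1_{D_4}u\|_2$. The second, $u_0$, solves $(H-E)u_0=0$ in $D_3$. By \eqref{mean}, both $\int bu$ and the values of $u$ on the support of $w$ are within $\delta P\|\1_{D_4}u\|_2$ of $u_0(p)$. Hence
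\begin{equation}\label{step1}
|\ell(\lambda_0B)-\ell(\lambda_0B')|=2\tau\big|\tr\big(S^*\Psi_{\lambda_0B}^\top(w-b\otimes b)\Psi_{\lambda_0B'}\big)\big|\le\frac{\tau\delta}{\kappa\sigma^2}PM=\tau\sigma PM .
\end{equation}

\smallskip
\emph{Step 2: reduction to the annulus.} Let $A=A_1+t\chi$ be a perturbation with $A_1$ supported in $D_2$ and $|t|\le1$. Put
$$
Z_0=[\Delta,\zeta]\Psi,\qquad Z_1=\chi(1-\zeta)\Psi,\qquad Z=Z_0+tZ_1 .
$$
Each $Z_i$ is $\chi^{1/2}$ times an operator whose squared Hilbert--Schmidt norm is at most $PM$. One checks that $\Psi_A=(1-\zeta)\Psi-G_AZ$. Therefore
\begin{equation}\label{box}
Y_AF=\Gamma^{1/2}(\zeta\Psi+G_AZ),\qquad FY_AF=\Psi^\top(1-\zeta)Z-Z^\top G_AZ .
\end{equation}
In particular, by \eqref{contr},
\begin{equation}\label{crude}
|\ell(A_1+t\chi)|\le PM/|\Im t| .
\end{equation}
We also introduce
$$
e(A)=\tr\Im(Z_0^*G_AZ_0)=\|(\Gamma-\Im A)^{1/2}G_AZ_0\|_2^2 .
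$$
From $G_AZ_0=-\zeta\Psi+G_AA\zeta\Psi$ and \eqref{contr} we get
\begin{equation}\label{ebound}
e(\lambda_0B')\le\tau\sigma^{-1}PM,\qquad e(t_0\chi)\le\kappa\tau\sigma^{-1}PM .
\end{equation}

\smallskip
\emph{Step 3: equivalent perturbations.} Let $A_1,A_2$ be $\ve$-equivalent and write $G_i=G_{A_i+t_0\chi}$. We claim that
\begin{equation}\label{close}
\|\chi^{1/2}(G_1-G_2)\chi^{1/2}\|\le\ve Py^{-2}.
\end{equation}
Take $\|h\|=1$ and $u=G_1\chi^{1/2}h$. Then $\zeta u=R_{A_1}h'$ with
$$
h'=[-\Delta,\zeta]u+\zeta\chi^{1/2}h-t_0\chi\zeta u+i\Gamma\zeta u .
$$
By \eqref{contr} and Caccioppoli's inequality, $\|h'\|\le P/y$ and $\|\1_{D_2}h'\|\le C(\eta/y)^{1/2}$. So $v=(R_{A_2}-R_{A_1})h'$ has norm at most $\eta^{-1/4}P/y$. On $D_6\setminus\overline{D_2}$ it solves $(H-E)v=0$ and has norm at most $\ve P/y$. Since $(H-E+A_2)v=(A_1-A_2)u$, we find
$$
G_2\chi^{1/2}h=u+\zeta v-G_2\big([-\Delta,\zeta]v+t_0\chi\zeta v-i\Gamma\zeta v\big).
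$$
Another use of \eqref{contr} and Caccioppoli's inequality proves \eqref{close}. By \eqref{box}, the values of $\ell$ at $A_1+t_0\chi$ and $A_2+t_0\chi$ differ by at most $\tau^3PM$, and so do those of $e$.

\smallskip
\emph{Step 4: passage to real potentials.} Let $\nu_1$ be the harmonic measure of the lower half-plane at $\lambda_0$, and $\nu_2$ that of the lower unit half-disc at $t_0$. By harmonicity,
\begin{equation}\label{poisson}
\ell(\lambda_0B')=\int\ell(\lambda\,b\otimes b+t_0\chi)\,d\nu_1(\lambda),\qquad e(\lambda_0B')=\int e(\lambda\,b\otimes b+t_0\chi)\,d\nu_1(\lambda).
\end{equation}
Under $\nu_1$ the variable $1/\lambda$ has the Cauchy law attached to the point $1/\lambda_0$. So the values not covered by Proposition \ref{synth} have $\nu_1$-measure at most $C\ve/\tau$. Let $\nu_1'$ be the restriction of $\nu_1$ to the other values, and $\nu_2'$ the restriction of $\nu_2$ to $[-1,1]$.

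On the arc, the density of $\nu_2$ is at most $Cy|\Im t|$. Thus \eqref{step1}, \eqref{crude}, \eqref{poisson} and Step 3 give
\begin{equation}\label{lin}
\Big|\ell(\lambda_0B)-\iint\ell(W_\lambda+t\chi)\,d\nu_2'(t)\,d\nu_1'(\lambda)\Big|\le\tau\sigma PM .
\end{equation}
The density of $\nu_2'$ is at most $y/(\pi|t-t_0|^2)$, whence $t^2d\nu_2'\le\kappa\tau\sigma^{-1}dt$. Let $A_1$ be any real perturbation supported in $D_2$. In \eqref{box} we treat $Z_1$ by \eqref{aver}, and $Z_0$ by the positivity and harmonicity of $e$. This gives
$$
\int\|Y_{A_1+t\chi}F\|_2^2\,d\nu_2'(t)\le3\,e(A_1+t_0\chi)+\kappa\tau\sigma^{-1}PM .
$$
We apply this to $W_\lambda$ and to $W_\lambda+\mu_\lambda b\otimes b$. By Step 3, \eqref{ebound} and \eqref{poisson},
$$
\iint\|Y_{W_\lambda+t\chi}F\|_2^2\,d\nu_2'd\nu_1'\le\frac\tau\sigma PM,\qquad
\iint\|Y_{W_\lambda+\mu_\lambda b\otimes b+t\chi}F\|_2^2\,d\nu_2'd\nu_1'\le\frac{\kappa\tau}\sigma PM .
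$$
By Lemma \ref{alg} (iii), the integral of $q(Y_{W_\lambda+t\chi})$ is at least $-\kappa^{1/2}\tau\sigma^{-1}PM=-\tau\sigma PM$. Lemma \ref{alg} (i) and \eqref{lin} now yield
$$
\Re\ell(\lambda_0B)\ge\iint\big(\Q[V+W_\lambda+t\chi]-\Q[V]\big)\,d\nu_2'd\nu_1'-\tau\sigma PM .
$$
We finish by integrating over $\theta$. The resulting rates are at most $C\tau^{-3}$, because $y\ge\tau^2$.
\end{proof}

\section{Spectral analysis for Gaussian Hamiltonians}

\subsection{Gaussian potentials}\label{gauss}

From now on $V=V_{\rm b}+V_\omega$, where $V_{\rm b}\in L^\infty(\R^2)$ is real and $V_\omega$ is subject to the following assumption.

\begin{Hypothesis}\label{hyp}
$V_\omega$ is a real centered stationary Gaussian field on $\R^2$. Its covariance $\mathsf C$ is H\"older continuous and compactly supported, and $\widehat{\mathsf C}(\xi)\ge c\,(1+|\xi|^2)^{-m}$ for some $c>0$ and some integer $m\ge2$.
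\end{Hypothesis}

Almost surely $V_\omega$ is continuous and $O(1+|x|)$, so \eqref{ham} is essentially self-adjoint on $C_c^\infty(\R^2)$ \cite[Thm.~X.38]{RS}. The energy $E$ ranges over a fixed compact interval. Constants may depend on this interval, on $\mathsf C$ and on $\|V_{\rm b}\|_\infty$. We refer to \cite{Bo} for the Cameron--Martin and Fernique theorems.

Let $v_j$, $j\in\Z^2$, be independent centered Gaussian fields, where $v_j$ has Cameron--Martin space $H_0^m(\Box_j^1)$ with norm $\|\cdot\|_m/\delta_0$. For $j$ in one residue class modulo $3$, these spaces are orthogonal in $H^m(\R^2)$. So the covariance operator of $\sum v_j$ is at most $9\delta_0^2(1-\Delta)^{-m}$. For small $\delta_0$ we can therefore write
$$
V_\omega=v_*+\sum\nolimits_jv_j
$$
with an independent centered Gaussian field $v_*$. All these fields have continuous versions. We fix an integer $n\ge4$ such that the covariance of $v_*$ vanishes at distances $\ge n-1$.

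We call $(v_*|_{\Box_k},v_k)$ the \emph{variable at the site $k$}. For $j\in\Z^2$ we set
$$
\Omega=\Box_j^{n+1},\qquad\NN_j=\{k:|k-j|\le3n\},\qquad I=\|\1_\Omega G\Gamma^{1/2}\|_2^2 .
$$
We still work in a square $\Lambda\supset\Box_j^{3n}$ and assume \eqref{stand}. We denote by $\E'$ any expectation of the form $\E[\varrho\,\cdot\,]$, where $\varrho$ is a bounded probability density depending only on the variables outside $\NN_j$. No constant will depend on $\varrho$ or $\Lambda$.

For $p\in\Box_j$, let $\Pi_pv_j$ be the $H^m$-projection of $v_j$ on the span of $\W_p$, $\chi$ and $w$. It is well defined, because these functions are smooth and compactly supported. The random variable
$$
N=\sup\nolimits_{\Box_j^1}|V-E|+\|\Pi_pv_j\|_m
$$
has Gaussian tails, uniformly in $p$ and $\eta$. Large values of $N$ are rare, but they could carry much of the mean of $M$. The next Lemma controls them.

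\begin{Lemma}\label{rare}
For fixed $k$ and small $\eta$ one has:
\begin{enumerate}
\item[(i)] $\E'I\le C$.
\item[(ii)] $\E'[N^kM;\,N>L]\le\eta\,\E'M$.
\item[(iii)] $\E'\big[\|B^{1/2}\Psi_{\lambda B}\|_2^2;\,N>1/r\big]\le L^Ce^{-1/r}\,\E'M$ for $\lambda=\tau e^{-i\theta}$ with $\sin\theta\ge\sigma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By a partition of unity, any $\chi_*\in C_c^\infty(\Box_j^{n+3})$ is the change of $V$ produced by a Cameron--Martin shift of the fields $v_k$, $k\in\NN_j$. So $V=V^\flat+t\chi_*$, where $t$ is a non-degenerate Gaussian variable independent of all the remaining coordinates.

(i) Take $\phi\in C_c^\infty(\Box_j^{n+2})$ equal to $1$ near $\overline\Omega$, and $\chi_*\ge0$ equal to $1$ on the support of $\phi$. For $X_1=\phi(1-\Delta)^{-1}\1_\Omega$ one has
$$
(H-E-i\Gamma)X_1=\1_\Omega+X_0+tX_1 .
$$
Here $X_0,X_1$ do not depend on $t$, satisfy $X_i=\chi_*^{1/2}X_i$, and $\E'\|X_i\|_2^2\le C$. Thus $G\1_\Omega=X_1-G(X_0+tX_1)$, and we integrate over $t$ using \eqref{ward} and \eqref{aver}.

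(ii) Now take $\chi_*\in C_c^\infty(\Omega)$ with values in $[0,1]$ and equal to $1$ on $\Box_j^n$. Let $X$ be the Gaussian vector formed by
\begin{itemize}
\item the conditional expectation of $v_*$ given $v_*|_{\Box_j^1}$,
\item the fields $v_k$ with $|k-j|\le2$,
\item the component of the other $v_k$ along their part of the shift producing $\chi_*$.
\end{itemize}
The remaining coordinates, which determine $\varrho$, are independent of $X$. Both $N$ and $t$ are functions of $X$, and we write $X=(t,X^\flat)$. The contribution of $X$ to $V$ has the form $\chi_*\,(t+z)$, with $z$ a bounded function determined by $X^\flat$. The variable $N_0=1+|t|+\sup|z|$ has Gaussian tails.

Replace $X$ by an independent copy and mark the new quantities with a tilde. They are independent of $X$, and $\E'\widetilde M=\E'M$. The resolvent identity and $\|G\|\le1/\eta$ give $M\le C\eta^{-2}(N_0+\widetilde N_0)^2\widetilde M$. So, for $N_1=N$ or $N_1=N_0$,
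$$
\E'[N_1^kM;\,N_1>L]\le C\eta^{-2}e^{-cL^2}\,\E'[N_0^2M].
$$
The right side is finite, since $\Lambda$ is bounded. The case $N_1=N_0$, $k=2$ gives
\begin{equation}\label{mom}
\E'[N_0^2M]\le2L^2\,\E'M,
\end{equation}
and then the case $N_1=N$ gives (ii).

(iii) We have
$$
\Psi_{\lambda B}=\widetilde\Psi-\lambda G_{\lambda B}B\widetilde\Psi-G_{\lambda B}\chi_*(t+z-\widetilde t-\widetilde z)\widetilde\Psi .
$$
By \eqref{contr}, the first two terms contribute at most $L^C\widetilde M$ to $\|B^{1/2}\Psi_{\lambda B}\|_2^2$. For the third, \eqref{ward} and \eqref{aver} give
$$
\int_\R\|B^{1/2}G_{\lambda B}\chi_*u\|^2dt\le\frac\pi{\tau\sigma}\|\1_\Omega u\|^2
$$
for every $u$ independent of $t$. Finally $\1_{N>1/r}\le e^{N-1/r}$ and $N\le C|t|+N^\flat$, where $N^\flat$ is a function of $X^\flat$ with Gaussian tails. Integrate over $t$, then over $X^\flat$, and use \eqref{mom}.
\end{proof}

\subsection{The estimate for one cell}\label{cell}

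Let $f:\Z^2\to\R$ be finitely supported. We set
$$
\D(f)=\sum_{|j-k|=1}(f_j-f_k)^2,\qquad\D_j=\sup\nolimits_\Omega|f-f_j|^2,
$$
so that $\sum_j\D_j\le C\D(f)$. We use the previous notations with $F=(f-f_j)\1_{\R^2\setminus\Omega}$.

\begin{Proposition}\label{one}
For small $\eta$ there is a real function $\beta_{j,\eta}$ of the variables in $\NN_j$, with $\|\beta_{j,\eta}\|_\infty\le\eta^{-1/3}$, such that for all $\E'$, all $f$ and all $\Gamma$ as in \eqref{stand}
$$
\E'\beta_{j,\eta}=0,\qquad\E'\big[\partial_j\Q(f)-\beta_{j,\eta}\Q(f)\big]\ge-L^{-2}\,\E'M-CL^3\D_j .
$$
\end{Proposition}

\begin{proof}
We first treat $F$ in place of $f$. Choose $a=C_0+3$, where $C_0$ is the absolute exponent in Proposition \ref{det}. By Lemma \ref{rare} (ii), $\E'[\sigma PM]\le CL^{-3}\E'M$.

The variable $z=\<B,v_j\>_m/(\delta_0\|B\|_m)$ is a standard Gaussian. Let $\vartheta(z)\in[0,1]$ be a rescaled smooth cut-off, equal to $1$ for $\delta_0|z|\le L$ and to $0$ for $\delta_0|z|\ge2L$. Note that $\vartheta=1$ if $N\le L$.

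We multiply Proposition \ref{det} (i) by $\vartheta$ and take expectations. The term $(1-\vartheta)\mathsf n(p)$ is negligible by Lemma \ref{rare} (ii). On the event $N\le1/r$ the potential is tame and we use Proposition \ref{det} (ii). On its complement, \eqref{arc}, the Cauchy--Schwarz inequality and Lemma \ref{rare} give $\E'[|\mathcal A_p|;N>1/r]\le L^Ce^{-1/(2r)}\E'M$. Hence
\begin{equation}\label{jumps}
\E'\mathsf n(p)\ge\E'\Big[\vartheta\,\mathcal J_p\Q+\1_{N\le1/r}\sum_W\int_{-1}^1\big(\Q[V+W+t\chi]-\Q[V]\big)\mathsf k\,dt\Big]-CL^{-3}\E'M .
\end{equation}

We regard each change of $V$ in \eqref{jumps} as a shift of $v_j$. By the Cameron--Martin formula, the first expectation on the right equals $\E'[(\beta_p'+\beta_p'')\Q]$, with two functions of the variables in $\NN_j$ that we now bound.

For the first, put $u(z)=\vartheta(z)e^{-z^2/2}$ and $d=\|B\|_m/\delta_0\le C\delta^{-m-1}$. Then
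$$
\beta_p'=\frac{e^{z^2/2}}\pi\int_0^\tau\big(u(z+\lambda d)+u(z-\lambda d)-2u(z)\big)\Big(\frac1{\lambda^2}-\frac1{\tau^2}\Big)d\lambda .
$$
Since $\tau dL\le1$, we get $|\beta_p'|\le C\tau d^2L^2\le L^C$.

For the second, the shifts $h=W+t\chi$ satisfy $\|h\|_m\le CL^{1/5}$. They start from configurations with $|\<h,v_j\>_m|\le\|h\|_m/r$. So the Cameron--Martin densities which occur are at most $\exp(CL^{2/5})$, and $|\beta_p''|\le L^C\exp(CL^{2/5})$.

We define $\beta_{j,\eta}=\int_{\Box_j}(\beta_p'+\beta_p'')\,dp$. It has the stated bound. Its mean is zero, as one sees by replacing $\Q$ with a constant. By Lemma \ref{alg} (ii),
$$
\E'\big[\partial_j\Q(F)-\beta_{j,\eta}\Q(F)\big]\ge-CL^{-3}\E'M .
$$

Finally, $\Q(f)=\Q(f-f_j)$. The function $f-f_j-F$ is supported in $\Omega$, bounded by $\D_j^{1/2}$, and zero on $\Box_j$. By Lemma \ref{alg} (ii), \eqref{defQ} and the Cauchy--Schwarz inequality,
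\begin{equation}\label{flat}
|\partial_j\Q(f)-\partial_j\Q(F)|\le L^{-3}M+CL^3\D_jI,\qquad|\Q(f)-\Q(F)|\le C\eta(M+\D_jI).
\end{equation}
We conclude by Lemma \ref{rare} (i).
\end{proof}

\subsection{A uniform bound for the scattering energy}\label{flow}

In the next statement $\Q(f)$ is the double integral in \eqref{defQ}, for the operator \eqref{ham} on the whole plane.

\begin{Theorem}\label{bound}
For every compact interval of energies there exist $\eta_0>0$ and $C$ with the following property. If $\Gamma:\Z^2\to(0,\eta_0]$ satisfies $\inf\Gamma>0$ and $\Gamma_j\le2\Gamma_k$ for $|j-k|=1$, then
$$
\E\,\Q(f)\le C\,\D(f)
$$
for every finitely supported $f:\Z^2\to\R$.
\end{Theorem}

\begin{proof}
We may replace $\Gamma_j$ by $\max\big(\Gamma_j,\eta_0\min(1,2^{|j|-R})\big)$ and then work in a large square $\Lambda$. Indeed, as $R$ and $\Lambda$ grow, the resolvents converge strongly, since $C_c^\infty$ is a core, and Fatou's lemma applies. So we assume that $\Gamma_j=\eta_0$ outside a finite set. For $s_0=\inf\Gamma\le s\le\eta_0$ we put
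$$
\Gamma^s=\max(\Gamma,s),\qquad J(s)=\{j:\Gamma_j<s\},
$$
and let $\Q_s$ be the scattering energy of $f$ for $\Gamma^s$. Let $\eta(s)$ be the power of $2$ in $(s/2,s]$. For $j\in J(s)$ the absorption $\Gamma^s$ satisfies \eqref{stand} with $\eta=\eta(s)$. We write $\beta_j=\beta_{j,\eta(s)}$, so that $\|\beta_j\|_\infty\le s^{-1/2}$.

\medskip
(i) \emph{The flow of laws.} We construct densities $e^\Phi$ with $\Phi=\sum_A\phi_A$, where $A$ runs over sets of sites and $\phi_A$ is a bounded function of the variables in $A$. Let $\Phi_j$ be the sum of the $\phi_A$ with $A\cap\NN_j\ne\varnothing$. We want
\begin{equation}\label{ode}
\dot\Phi=-\sum_{j\in J(s)}\beta_j\,e^{-\Phi_j},\qquad\phi_A(s_0)=0 .
\end{equation}
Expand the exponential and assign the term $\beta_j\phi_{A_1}\cdots\phi_{A_l}$ to the set $\NN_j\cup A_1\cup\dots\cup A_l$. This turns \eqref{ode} into a locally Lipschitz system for finitely many bounded functions, with coefficients piecewise constant in $s$.

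To bound its solution we use shrinking weights, as in abstract Cauchy--Kowalevski theorems. For a function $\varkappa(s)\in[0,1]$ put
$$
m_k=\sum_{A\ni k}e^{\varkappa|A|}\|\phi_A\|_\infty,\qquad m_k'=\sum_{A\ni k}|A|\,e^{\varkappa|A|}\|\phi_A\|_\infty .
$$
A term is assigned to a set containing $k$ only if $k\in\NN_j$ or $k\in A_i$ for some $i$. There are at most $C$ possible $j$ in the first case, and at most $C|A_i|$ in the second. So, as long as all $m_k\le1$,
$$
\sum_{A\ni k}e^{\varkappa|A|}\|\dot\phi_A\|_\infty\le C_1s^{-1/2}(1+m_k').
$$
With $\varkappa(s)=1-2C_1\sqrt s$ this gives $\dot m_k\le C_1s^{-1/2}$. Hence, if $\eta_0$ is small, the solution exists on $[s_0,\eta_0]$ and
\begin{equation}\label{small}
\|\Phi_j\|_\infty\le C\sqrt s\qquad\text{for every }j\in\Z^2 .
\end{equation}
The function $\varrho_j=e^{\Phi-\Phi_j}$ depends only on the variables outside $\NN_j$. By \eqref{ode}, $\frac d{ds}e^\Phi=-\sum_j\beta_j\varrho_j$. This has mean zero, so $\E e^\Phi=1$.

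\medskip
(ii) \emph{The differential inequality.} Let $\mathsf q(s)=\E[e^\Phi\Q_s]$. For almost every $s$,
$$
\dot{\mathsf q}=\sum_{j\in J(s)}\E\big[\varrho_j(\partial_j\Q_s-\beta_j\Q_s)\big]+\sum_{j\in J(s)}\E\big[\varrho_j(e^{\Phi_j}-1)\,\partial_j\Q_s\big].
$$
Write $M_j,I_j$ for the quantities $M,I$ attached to $j$. We apply Proposition \ref{one} to the first sum. For the second we use \eqref{small} and the bound $|\partial_j\Q_s|\le3M_j+CL^3\D_jI_j$, which follows from \eqref{flat}. With Lemma \ref{rare} (i) we get
$$
\dot{\mathsf q}\ge-\frac C{\log^2s}\sum_{j\in J(s)}\E[e^\Phi M_j]-C|\log s|^3\,\D(f).
$$
Since $\Q_s=\sum_k\Gamma_k^s\,\|\1_{\Box_k}G(\Gamma^s)^{1/2}(f-f_k)\|_2^2$ and the squares $\Omega$ have bounded overlap,
$$
\sum_{j\in J(s)}M_j\le\frac Cs\,\Q_s+C\sum_{j\in J(s)}\D_jI_j .
$$
Therefore
$$
\dot{\mathsf q}\ge-\frac C{s\log^2s}\,\mathsf q-C|\log s|^3\,\D(f).
$$
Both coefficients are integrable at $0$. Gronwall's lemma gives
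$$
\E\,\Q(f)=\mathsf q(s_0)\le C\big(\mathsf q(\eta_0)+\D(f)\big).
$$

\medskip
(iii) \emph{The end point.} For $s=\eta_0$ the absorption is constant and $\Q_s=\eta_0^2\|[f,G]\|_2^2$. Let $\mathsf R=(1-\Delta_\Lambda)^{-1}$ and $U=1+E+i\eta_0-V$. From $G=\mathsf R+\mathsf RUG$ one gets
$$
[f,G]=(1+GU)\,[f,\mathsf R]\,(1+UG).
$$
We have $\|G\|\le1/\eta_0$. Also $\E[e^\Phi|U(x)|^4]\le C$ for all $x$, by \eqref{small}, because $V|_{\Box_j}$ is independent of $\varrho_j$. Hence $\mathsf q(\eta_0)\le C\|[f,\mathsf R]\|_2^2$. The kernel of $\mathsf R$ is dominated by that of $(1-\Delta)^{-1}$, which is locally square integrable and decays exponentially. So $\|[f,\mathsf R]\|_2^2\le C\D(f)$.
\end{proof}

\subsection{The absolutely continuous spectrum}\label{spec}

\begin{Theorem}\label{main}
Let $V_\omega$ satisfy Hypothesis \ref{hyp} and let $V_{\rm b}$ be bounded and real. Then almost surely $H_\omega=-\Delta+V_{\rm b}+V_\omega$ has no absolutely continuous spectrum.
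\end{Theorem}

\begin{proof}
Fix a compact interval of energies and take $\eta_0$ from Theorem \ref{bound}. Let $\Upsilon_j=\eta_02^{-|j|-1}$ and $\Gamma=\Upsilon+\eta$ with $0<\eta\le\eta_0/2$. We claim that for each $E$ and each $u\in L^2(\R^2)$
\begin{equation}\label{leak}
\lim_{\eta\to0}\E\,\eta\|G\Upsilon^{1/2}u\|^2=0 .
\end{equation}
By \eqref{contr}, $\|\eta^{1/2}G\Upsilon^{1/2}\|\le1$. So we may assume that $\|u\|=1$ and that $u$ is supported in some $\Box_0^R$.

Since the lattice $\Z^2$ is recurrent, there are functions $f$, equal to $1$ on $\Box_0^R$ and supported in a larger square $\Box'$, with $\D(f)$ arbitrarily small. Theorem \ref{bound} gives
$$
\E\,\eta\|\1_{\R^2\setminus\Box'}G\Upsilon^{1/2}u\|^2\le\E\,\Q(f)\le C\D(f).
$$
On the other hand, \eqref{contr} gives $\eta\|\1_{\Box'}G\Upsilon^{1/2}u\|^2\le\eta/\inf_{\Box'}\Upsilon$, which tends to $0$. This proves \eqref{leak}.

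We integrate \eqref{leak} over $E$, for $u$ in a countable dense set, and use a diagonal argument. We obtain a sequence $\eta_k\to0$ along which $\eta^{1/2}G\Upsilon^{1/2}\to0$ strongly, for almost every $(\omega,E)$.

Now let $G^0=(H_\omega-E-i\eta)^{-1}$ and $\varphi=\Upsilon^{1/2}u$. The resolvent identity reads
\begin{equation}\label{last}
G^0\varphi=G\Upsilon^{1/2}\big(u-i\Upsilon^{1/2}G^0\varphi\big).
\end{equation}
The parametrix in the proof of Lemma \ref{rare} (i) shows that $\|\1_{\Box_j}(H_\omega-i)^{-1}\|_2=O(1+|j|)$ almost surely. So $\Upsilon^{1/2}\1_J(H_\omega)$ is Hilbert--Schmidt for every bounded interval $J$. The resolvent of a self-adjoint operator, placed between two Hilbert--Schmidt operators, has boundary values in Hilbert--Schmidt norm at almost every real point \cite[Thm.~6.1.9]{Ya}. We take $J$ containing our energies in its interior, and note that $G^0\1_{\R\setminus J}(H_\omega)$ converges in norm. It follows that $\Upsilon^{1/2}G^0\varphi$ converges in $L^2$ as $\eta\to0$, for almost every $E$.

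By \eqref{last}, for almost every $(\omega,E)$,
$$
\Im\<\varphi,G^0\varphi\>=\eta\|G^0\varphi\|^2\longrightarrow0\qquad\text{along }\eta_k .
$$
Thus the spectral measure of $\varphi$ almost surely has no absolutely continuous part in our interval. This holds for a countable dense set of vectors $\varphi$, and for countably many intervals covering $\R$.
\end{proof}

A constant absorption gives a bound for the Kubo conductivity with relaxation time $1/\eta$.

\begin{Corollary}
Assume in addition that $V_{\rm b}$ is $\Z^2$-periodic. Then, locally uniformly in $E$,
$$
\limsup_{\eta\to0}\ \eta^2\sum_{k\in\Z^2}|k|^2\;\E\big\|\1_{\Box_0}(H_\omega-E-i\eta)^{-1}\1_{\Box_k}\big\|_2^2<\infty .
$$
\end{Corollary}

\begin{proof}
Apply Theorem \ref{bound} with $\Gamma=\eta$. Take $f$ equal to a coordinate of $j$ for $|j|\le2R$, with $\D(f)\le CR^2$. In $\Q(f)$ keep only the pairs of cells $(j,j+k)$ with $|j|,|k|\le R$. Use stationarity, divide by $R^2$ and let $R\to\infty$.
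\end{proof}

\subsection{Some examples}

\begin{Example}
{\rm Let $u\ne0$ be a real, even, bounded function with compact support, and let
$$
\mathsf C(x)=\lambda^2e^{-|x|}\,(u*u)(x).
$$
Then $\widehat{\mathsf C}$ is a positive multiple of the convolution of $(1+|\xi|^2)^{-3/2}$ with $\widehat u^{\,2}$. So Hypothesis \ref{hyp} holds for every $\lambda\ne0$. Replacing $e^{-|x|}$ by the kernel of $(1-\Delta)^{-m}$, one gets potentials with any prescribed finite number of derivatives. One may also add any other compactly supported H\"older covariance.}
\end{Example}

\begin{Example}
{\rm A bounded periodic $V_{\rm b}$ gives purely absolutely continuous spectrum, and suitable quasi-periodic ones give an absolutely continuous component at high energies \cite{KS}. By Theorem \ref{main}, an arbitrarily weak Gaussian potential from the previous Example destroys all of it.

More generally, as in \cite{Ma}, let $\Theta$ be a continuous action of $\R^2$ on a compact space $\Sigma$. For a real continuous function $h$ on $\Sigma$, take $V_{\rm b}(x)=h(\Theta_x\varsigma)$. Then for \emph{every} $\varsigma\in\Sigma$ the operator \eqref{ham} almost surely has purely singular spectrum, whatever the quasi-orbit of $\varsigma$ may be.}
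\end{Example}

\end{document}
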